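\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{main}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hk}{\mathcal{H}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}}

\begin{document}
\title[Supersingular cycles and the Tate conjecture]
{Supersingular cycles and the Tate conjecture for Siegel modular varieties}
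\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every genus, the irreducible components of the supersingular locus of a Siegel modular variety span the Saito--Kurokawa part of its cohomology in their degree. No genericity assumption is made. For a large class of local systems they span the whole interior cohomology in that degree. This gives new cases of the Tate conjecture and a geometric Jacquet--Langlands transfer. The main step is a vanishing theorem for the homology of moduli spaces of polarized $p$-divisible groups.
\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p>2$, an algebraic closure $k$ of $\FF_p$, an integer $g\geq 2$, and an integer $N\geq 3$ prime to $p$. Let $G=GSp_{2g}$. Let $X$ be the moduli space over $k$ of principally polarized abelian varieties of dimension $g$ with level $N$ structure. It is smooth of dimension $d=g(g+1)/2$. Its supersingular locus $S$ is projective. By \cite{RZ}, Theorem 6.30, it is uniformized by the reduced subscheme $\M_{\red}$ of the moduli space of quasi-isogenies of a supersingular principally polarized $p$-divisible group. Let $J$ be the group of self-quasi-isogenies of this $p$-divisible group that respect the polarization up to a scalar.

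Viehmann \cite{Vie} determined the dimension and the components of such moduli spaces for all Newton polygons. The supersingular case goes back to Li and Oort \cite{LO}. The group $J$ permutes the irreducible components of $\M_{\red}$ transitively, and their dimension is $s=\lfloor g^2/4\rfloor$. Let $c=d-s$ be the codimension of $S$. Then
\begin{equation}\label{eqdelta}
2s=d-\delta,\qquad 2c=d+\delta,\qquad\text{where }\delta=\lceil g/2\rceil
\end{equation}
is the defect, that is, the difference of the $\Q_p$-ranks of $G$ and $J$.

A main reason to study components of basic loci is that they are algebraic cycles with a large Hecke symmetry, so that one can hope to prove cases of the Tate conjecture with them. This was done by Tian and Xiao \cite{TX}, by Helm, Tian and Xiao \cite{HTX}, and in great generality by Xiao and Zhu \cite{XZ}. See \cite{vdH} for an extension to ramified groups. These results concern the middle degree. They require the defect to vanish and the Satake parameter to be sufficiently general. By (\ref{eqdelta}) they do not apply to any Siegel modular variety. For $g=2$, Weissauer \cite{Wei} described the divisor classes in characteristic zero, and van Hoften \cite{vH} obtained a Jacquet--Langlands transfer from the supersingular locus at paramodular level. In this paper we treat the supersingular cycles on $X$ for all $g$.

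Fix a prime $\ell\neq p$ and an isomorphism $\Ql\cong\mathbb{C}$. Absolute values are always taken in $\mathbb{C}$. Let $V$ be the $\Ql$-local system on $X$ attached to an algebraic representation of $G$. For an irreducible component $Z$ of $S$, let $Z^{\circ}$ be the set of points of $Z$ at which $S$ is smooth. We consider the cycle class map
\[
\cl:\bigoplus_{Z}H^0(Z^{\circ},V)\longrightarrow H^{2c}_c(X,V)(c).
\]

Let $\Hk$ be the spherical Hecke algebra of $Sp_{2g}(\Q_p)$ over $\Ql$. It acts on the cohomology of $X$, because this agrees with the cohomology of the Siegel modular variety in characteristic zero. A character $\varphi$ of $\Hk$ is given by its Satake parameters $\alpha_1(\varphi),\dotsc,\alpha_g(\varphi)$, which are unique up to permutation and inversion. We use the normalization in which they have absolute value $1$ for tempered representations. The \emph{exponents} of $\varphi$ are the numbers $\bigl|\log_p|\alpha_j(\varphi)|\bigr|$, arranged as
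\[
e_1\geq e_2\geq\dotsb\geq e_g\geq 0.
\]
We say that $\varphi$ is of \emph{Saito--Kurokawa type} if
\begin{equation}\label{eqSK}
(e_1,\dotsc,e_g)=\begin{cases}(\frac12,\frac12,\dotsc,\frac12)&\text{for even }g,\\[2pt]
(1,\frac12,\dotsc,\frac12)&\text{for odd }g.\end{cases}
\end{equation}
These are the exponents of the unitary unramified principal series of $J$ (Remark \ref{remtemp}). For $g=2$ they are the exponents of the classical Saito--Kurokawa lifts. A subscript $\varphi$ denotes the generalized eigenspace of $\varphi$.

\begin{main}\label{thmSK}
Let $\varphi$ be of Saito--Kurokawa type. Then $H^n_c(X,V)_{\varphi}=0$ for $n>2c$, and $H^{2c}_c(X,V)(c)_{\varphi}$ is contained in the image of $\cl$.

In particular, every class in $H^{2c}_c(X,\Ql)(c)_{\varphi}$ is a linear combination of classes of irreducible components of $S$.
\end{main}

Thus the Tate conjecture holds for this part of the cohomology. Only the absolute values of the Satake parameters enter the hypothesis, and the parameters are allowed to coincide. Nonzero classes of this kind exist in every genus (Remark \ref{remexist}). For nonconstant $V$ we obtain algebraic cycles on the powers of the universal abelian variety (Corollary \ref{corKS}). We also obtain a Jacquet--Langlands transfer to the definite quaternionic unitary group that does not use the trace formula (Corollary \ref{corJL}).

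For many local systems no condition on Hecke eigenvalues is needed. Write $H^n_!$ for the image of $H^n_c$ in $H^n$.

\begin{main}\label{thmint}
Let $V$ be attached to an irreducible representation whose restriction to $Sp_{2g}$ has highest weight $\xi_1\geq\dotsb\geq\xi_g\geq0$. Assume that no three of the $\xi_j$ are equal and that $\xi_{2\lfloor g/2\rfloor}>0$. Then $H^n_!(X,V)=0$ for $n>2c$, and $\cl$ induces a surjection
\[
\bigoplus_Z H^0(Z^{\circ},V)\longrightarrow H^{2c}_!(X,V)(c).
\]
\end{main}

Both results follow from a Lefschetz theorem for the supersingular locus. We call $\varphi$ \emph{short} if there are no three distinct indices $j_1,j_2,j_3$ and no choice of signs such that
\begin{equation}\label{eqshort}
\alpha_{j_1}(\varphi)^{\pm1}=p\,\alpha_{j_2}(\varphi)^{\pm1}=p^2\alpha_{j_3}(\varphi)^{\pm1}.
\end{equation}
Comparing the outer terms, one sees that $\varphi$ is short whenever $e_1+e_2<2$.

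\begin{main}\label{thmlef}
Let $\varphi$ be short.
\begin{enumerate}
\item If $i<d-(e_1+\dotsb+e_g)$, then $H^i(X,V)_{\varphi}=0$.
\item If $i<d-(e_1+\dotsb+e_{g-1})$, then the kernel of $H^i(X,V)\to H^i(S,V)$ is annihilated by an element $T\in\Hk$ with $\varphi(T)\neq0$. In particular, restriction to $S$ is injective on $H^i(X,V)_{\varphi}$.
\end{enumerate}
\end{main}

For $\varphi$ of Saito--Kurokawa type the range in (2) reaches $i=2\dim S$. This is twice the range that the weak Lefschetz theorem gives for a complete intersection of the same dimension.

Theorems \ref{thmSK} and \ref{thmlef} do not use the classification of automorphic representations. Theorem \ref{thmint} uses Arthur's classification \cite{Art}, whose outstanding hypotheses are the subject of \cite{AGIKMS} and \cite{HD}. Our results have the following limits. We construct no cycles for the Tate classes of Saito--Kurokawa type in degrees below $2c$. We do not determine the kernel of $\cl$. We also do not treat characters that are not short, such as that of the trivial representation for $g\geq3$.

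The frame of the proof is the method that Koshikawa \cite{Ko1} and Hamann and Lee \cite{HL}, following Caraiani and Scholze \cite{CS}, use to show that generic cohomology vanishes outside the middle degree. Mantovan's formula expresses the contribution of a Newton stratum through an Igusa variety and a Rapoport--Zink space. The idea of discarding strata by means of the parameters of Fargues and Scholze \cite{FS} is Koshikawa's. Liu \cite{Liu} applies it to non-generic parameters in signature $(1,n)$. In our situation it removes the Newton polygons that have a slope other than $0$, $\frac12$ and $1$.

The remaining Rapoport--Zink spaces have dimensions up to $\lfloor g^2/4\rfloor$ and do contribute, so one needs a sharp bound for the degrees in which they do. This bound is the new ingredient. We obtain it by estimating the Frobenius eigenvalues on their homology in two ways. As the irreducible components are projective, Deligne's theorem gives a lower bound in terms of the degree. The local Eichler--Shimura relation \cite{Ko2} gives an upper bound in terms of the exponents.

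Section \ref{secnot} collects the known results that we need. Section \ref{secfrob} contains the two estimates, and Section \ref{secloc} the local vanishing theorem. Theorem \ref{thmlef} is proved in Section \ref{seclef}, Theorem \ref{thmSK} and its corollaries in Section \ref{seccyc}, and Theorem \ref{thmint} in Section \ref{secint}.

\section{Notation and preliminary results}\label{secnot}

Let $W=W(k)$, and let $C$ be the completion of an algebraic closure of $W[1/p]$.

\subsection{Hecke algebras}
The Satake isomorphism identifies $\Hk$ with the ring of Laurent polynomials in $\alpha_1,\dotsc,\alpha_g$ that are invariant under permutations and inversions of the variables. We regard $\Hk$ as the subalgebra of the spherical Hecke algebra of $G(\Q_p)$ spanned by the double cosets whose multiplier is a unit. Each such double coset is equal to its inverse. So there is no difference between left and right actions of $\Hk$, and its elements are self-adjoint for Poincar\'e duality. For a subring $O\subset\Ql$, let $\Hk_O$ be the $O$-span of these double cosets.

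We say that an $\Hk$-module is \emph{$\varphi$-null} if it is annihilated by some $T\in\Hk$ with $\varphi(T)\neq0$.

\subsection{Rapoport--Zink spaces}\label{secRZ}
Let $b$ be a symmetric Newton polygon of height $2g$. Let $\XX$ be a principally polarized $p$-divisible group over $k$ with this Newton polygon. Let $\M_b$ be the formal scheme over $W$ that classifies principally polarized $p$-divisible groups together with a quasi-isogeny modulo $p$ from $\XX$ respecting the polarizations up to a scalar (\cite{RZ}, Theorem 3.25). It is formally smooth of relative dimension $d$, and the irreducible components of $\M_{b,\red}$ are projective (\cite{RZ}, Proposition 2.32). Let $M_b$ be its generic fibre over $C$. This is the local Shimura variety of level $G(\Z_p)$ (\cite{SW}, Corollary 24.3.5).

Let $2h$ be the multiplicity of the slope $\frac12$ in $b$. The group of self-quasi-isogenies acting on $\M_b$ is
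\begin{equation}\label{eqJ}
J_b=\prod_{\lambda<\frac12}GL_{n_{\lambda}}(D_{\lambda})\times J'.
\end{equation}
Here $\lambda$ runs through the slopes of $b$ below $\frac12$, and $D_{\lambda}$ is a central division algebra over $\Q_p$ whose index is the denominator of $\lambda$. For $h>0$ we have $J'=J_{b'}$, where $b'$ is the supersingular polygon of height $2h$. For $h=0$ we have $J'=\Q_p^{\times}$.

Suppose that all slopes of $b$ lie in $\{0,\frac12,1\}$ and that $h>0$. Separating the \'etale and the bi-infinitesimal part gives a $J_b$-equivariant isomorphism
\begin{equation}\label{eqHN}
\M_{b,\red}\cong \bigl(GL_{g-h}(\Q_p)/GL_{g-h}(\Z_p)\bigr)\times\M_{b',\red},
\end{equation}
see \cite{Vie}, Section 2.3.

The groups $H^n_c(M_b,\Z_{\ell})$ vanish unless $0\leq n\leq 2d$. They carry commuting actions of $J_b$, of the spherical Hecke algebra of $G(\Q_p)$, and of the Weil group of $\Q_p$. They are smooth and finitely generated as representations of $J_b$ (\cite{FS}, Theorem IX.3.1, together with the noetherianity proved in \cite{DHKM}). We put
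\[
\HH_i(b)=H^{2d-i}_c(M_b,\Z_{\ell})\otimes\Ql.
\]

Let $Y$ be a finite union of irreducible components of $\M_{b,\red}$. As $\M_b$ is formally smooth, the open tube of $Y$ in $M_b$ has the same cohomology as $Y$ (\cite{Ber}, Section 3). These tubes are smooth of dimension $d$ and exhaust $M_b$. Poincar\'e duality on them gives
\begin{equation}\label{eqhom}
\HH_i(b)\cong\varinjlim_Y H^i(Y,\Ql)^{\vee}(-d),
\end{equation}
see \cite{Hub} for the passage from torsion to $\ell$-adic coefficients. Thus $\HH_i(b)$ is the $i$th homology of $\M_{b,\red}$, up to a twist. The isomorphism is equivariant for $J_b$. If $\XX$ is defined over a finite field, it is also equivariant for the resulting Galois action.

\subsection{Parameters}
A \emph{quotient} of $\HH_i(b)$ will mean a pair $(\chi,\rho)$ of the following kind: $\chi$ is a character of $\Hk$, $\rho$ is an irreducible smooth $\Ql$-representation of $J_b$, and there is a nonzero $J_b$-equivariant map $u:\HH_i(b)\to\rho$ with $u\circ T=\chi(T)u$ for all $T\in\Hk$.

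\begin{lemma}\label{lemsupp}
Let $\Sigma\subset\Spec\,\Hk$ be a closed subset that contains $\chi$ for every quotient $(\chi,\rho)$ of $\HH_i(b)$. If $\varphi\notin\Sigma$, then $\HH_i(b)$ is $\varphi$-null.
\end{lemma}
\begin{proof}
Choose $T\in\Hk$ vanishing on $\Sigma$ with $\varphi(T)\neq0$. Suppose that $\HH_i(b)[1/T]$ is nonzero. It is finitely generated over the group ring $\Hk[1/T][J_b]$, so it has a simple quotient $\rho$. The dimension of $\rho$ is countable and $\Ql$ is uncountable. By Schur's lemma, $\Hk[1/T]$ therefore acts on $\rho$ through a character $\chi$. Then $\rho$ is irreducible under $J_b$, and $(\chi,\rho)$ is a quotient of $\HH_i(b)$ with $\chi(T)\neq0$. This is a contradiction. Hence some power of $T$ kills a finite set of generators of $\HH_i(b)$, and so kills $\HH_i(b)$.
\end{proof}

Write an irreducible representation of the group (\ref{eqJ}) as $\rho=(\boxtimes_{\lambda}\rho_{\lambda})\boxtimes\rho'$. Fargues and Scholze attach semisimple parameters to the factors. We view the parameter of $\rho_{\lambda}$ as a representation $\phi_{\lambda}$ of the Weil group. The parameter of $\rho'$ has values in $GSpin_{2h+1}$. Composing it with the standard representation of $SO_{2h+1}$ gives a representation $\phi(\rho')$ of dimension $2h+1$.

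The next statement is known. We recall how it follows from \cite{FS}, as in \cite{Ko1}, Section 4.

\begin{proposition}\label{propFS}
Let $(\chi,\rho)$ be a quotient of $\HH_i(b)$. There are unramified characters $\eta_{\lambda}$ such that
\[
\bigoplus_{\lambda<\frac12}\Bigl((\phi_{\lambda}\otimes\eta_{\lambda})\oplus(\phi_{\lambda}\otimes\eta_{\lambda})^{\vee}\Bigr)\oplus\phi(\rho')
\]
is unramified, with Frobenius eigenvalues $1,\alpha_1(\chi)^{\pm1},\dotsc,\alpha_g(\chi)^{\pm1}$.
\end{proposition}
\begin{proof}
Consider the compact induction $P$ of the trivial representation from $G(\Z_p)$ to $G(\Q_p)$, extended by zero to a sheaf on $\mathrm{Bun}_G$. Up to shift and twist, $R\Gamma_c(M_b,\Ql)$ is obtained from it by applying a Hecke functor and restricting to the stratum of $b$ (\cite{FS}, Section IX.3). Excursion operators commute with these functors.

Take an excursion operator that comes from the quotient $SO_{2g+1}$ of the dual group of $G$. The parameter of an unramified representation is its Satake parameter. So the operator acts on $P$, and hence on $\HH_i(b)$, by the element of $\Hk$ obtained by evaluating it on unramified parameters. On representations of $J_b$ it acts through the excursion operators of $J_b$ and the Levi embedding of dual groups, twisted by an unramified cocycle that is central in the Levi subgroup (\cite{FS}, Theorem IX.7.2).

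The existence of $u$ shows that the two resulting scalars on $\rho$ agree. Thus the Satake parameter of $\chi$ and the twisted parameter of $\rho$ are conjugate in $SO_{2g+1}$. The image of the Levi subgroup in $SO_{2g+1}$ is a product of general linear groups and $SO_{2h+1}$, and the latter has trivial centre. Since parameters are compatible with products (\cite{FS}, Proposition IX.6.2), the assertion follows.
\end{proof}

\section{Frobenius eigenvalues in the supersingular case}\label{secfrob}

In this section $h\geq1$, and $b'$ is the supersingular polygon of height $2h$. We use the notation of Section \ref{secnot} in genus $h$. The Hecke algebra of $Sp_{2h}(\Q_p)$ is denoted by $\Hk'$, and $d(h)=h(h+1)/2$.

Choose an elliptic curve $E$ over $\FF_p$ whose Frobenius endomorphism $\pi$ satisfies $\pi^2=-p$. Take $\XX=E[p^{\infty}]^h$ with the product polarization. Then $\M_{b'}$ descends to $\Z_p$, and all elements of $J_{b'}$ are defined over $\FF_{p^2}$. Let $F$ be the geometric Frobenius of $\FF_{p^2}$, acting on $\HH_i(b')$ through (\ref{eqhom}). It commutes with $J_{b'}$.

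The action of the Weil group mentioned in Section \ref{secRZ} comes from a different descent datum, the one of \cite{RZ}, 3.48. In its definition the quasi-isogeny is modified by the relative Frobenius of $\XX$, which is $\pi$. So the two descent data differ by the action of $\pi^{\pm1}\in J_{b'}$. Let $\Phi$ be the action of a geometric Frobenius element of the Weil group, and let $z$ be the action of the scalar $p\in J_{b'}$. As $-1$ acts trivially on $\M_{b'}$, we get
\begin{equation}\label{eqPhi}
\Phi^2=z^{\pm1}F.
\end{equation}
The sign will play no role. In particular, $F$ commutes with $\Hk'$.

\begin{lemma}\label{lemlower}
There is a monic polynomial $P_{h,i}$ with $P_{h,i}(F)=0$ on $\HH_i(b')$, all of whose roots $\gamma$ satisfy $|\gamma|\geq p^{2d(h)-i}$.
\end{lemma}
\begin{proof}
Choose finitely many generators of $\HH_i(b')$ as a representation of $J_{b'}$. By (\ref{eqhom}) they lie in the image of $H^i(Y,\Ql)^{\vee}(-d(h))$ for some finite union $Y$ of irreducible components. After adding the finitely many conjugates of $Y$, we may assume that $Y$ is defined over $\FF_{p^2}$. Let $P_{h,i}$ be the characteristic polynomial of $F$ on $H^i(Y,\Ql)^{\vee}(-d(h))$. The operator $P_{h,i}(F)$ kills the generators and commutes with $J_{b'}$, so it is zero.

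Since $Y$ is projective, $H^i(Y,\Ql)$ has weights at most $i$ (\cite{Del}, 3.3.4). Its twisted dual therefore has weights at least $2d(h)-i$. An eigenvalue of $F$ of weight $w$ has absolute value $p^w$.
\end{proof}

For $\varepsilon\in\{\pm1\}^h$ put $\alpha^{\varepsilon}=\alpha_1^{\varepsilon_1}\dotsm\alpha_h^{\varepsilon_h}$. The polynomial
\[
Q(x)=\prod_{\varepsilon\in\{\pm1\}^h}\bigl(x-p^{d(h)}\alpha^{\varepsilon}\bigr)
\]
has coefficients in $\Hk'$.

\begin{lemma}\label{lemupper}
We have $Q(F)=0$ on $\HH_i(b')$.
\end{lemma}
\begin{proof}
By the local Eichler--Shimura relation (\cite{Ko2}, Theorem 1.1), $\Phi$ is annihilated by the Hecke polynomial
\[
R(x)=\prod_{\varepsilon}\bigl(x-p^{d(h)/2}\beta_{\varepsilon}\bigr).
\]
Its coefficients lie in the spherical Hecke algebra of $GSp_{2h}(\Q_p)$. The $\beta_{\varepsilon}$ are the weights of the spin representation, or of its dual, depending on conventions. In either case $\beta_{\varepsilon}^2=\omega^{\pm1}\alpha^{\varepsilon}$, where $\omega$ is the Hecke operator of the scalar $p$. The operator $\omega$ acts on $M_{b'}$ as $z^{\pm1}$.

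Modulo $\omega-1$ we thus have $R(x)R(-x)=Q(x^2)$. By (\ref{eqPhi}), it follows that $Q(F)$ vanishes on $\HH_i(b')/(z-1)\HH_i(b')$.

The valuation of the scalar relating the two polarizations is locally constant on $\M_{b'}$. It defines a $\Z$-grading on $\HH_i(b')$. The operators $F$ and $\Hk'$ preserve this grading, while $z$ is an automorphism of degree $\pm2$. So each graded piece injects into the quotient by $z-1$, and $Q(F)$ vanishes on it.
\end{proof}

\section{The homology of the Rapoport--Zink spaces}\label{secloc}

We return to genus $g$. Fix a short character $\varphi$, and put $E_h=e_1+\dotsb+e_h$ for $0\leq h\leq g$.

\begin{theorem}\label{thmloc}
Let $b$ be a symmetric Newton polygon of height $2g$.
\begin{enumerate}
\item If $b$ has a slope outside $\{0,\frac12,1\}$, then $\HH_i(b)$ is $\varphi$-null for all $i$.
\item Suppose that all slopes of $b$ lie in $\{0,\frac12,1\}$, and that $\frac12$ has multiplicity $2h$. Then $\HH_i(b)$ is $\varphi$-null for $i<d(h)-E_h$.
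\end{enumerate}
\end{theorem}

\begin{proof}
(1) By symmetry there is a slope $\lambda$ with $0<\lambda<\frac12$. Its denominator $r$ is at least $3$. Let $(\chi,\rho)$ be a quotient of $\HH_i(b)$. By \cite{HKW}, Theorem 1.0.3, $\phi_{\lambda}$ is the semisimplification of the usual Langlands parameter of $\rho_{\lambda}$. For a representation of $GL_{n_{\lambda}}(D_{\lambda})$, this parameter is a sum of indecomposable Weil--Deligne representations whose dimensions are divisible by $r$.

By Proposition \ref{propFS}, $\phi_{\lambda}$ is unramified. Each summand is therefore an unramified twist of a special representation of dimension at least $3$. So $\phi_{\lambda}\otimes\eta_{\lambda}$ has three Frobenius eigenvalues of the form $x,px,p^2x$. By Proposition \ref{propFS} again, the Satake parameters of $\chi$ can be chosen such that these are three of them. Thus $\chi$ is not short.

The characters that are not short form a closed subset of $\Spec\,\Hk$, namely the image of the locus (\ref{eqshort}) under the finite map $\mathbb{G}_m^g\to\Spec\,\Hk$. It does not contain $\varphi$, so Lemma \ref{lemsupp} applies.

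(2) For $h=0$ the condition is $i<0$, and there is nothing to prove. Let $h>0$, and let $(\chi,\rho)$ be a quotient of $\HH_i(b)$. By (\ref{eqHN}) and (\ref{eqhom}), the restriction of $\HH_i(b)$ to $J'=J_{b'}$ is a direct sum of copies of $\HH_i(b')$. The restriction of $\rho$ to $J'$ is a direct sum of copies of $\rho'$. Hence
\[
\Hom_{J'}(\HH_i(b'),\rho')\neq0.
\]
This space is finite-dimensional, because $\HH_i(b')$ is finitely generated and $\rho'$ is admissible. The commuting operators $\Hk'$ and $F$ have a common eigenvector in it. Let $\chi'$ and $\gamma$ be the eigenvalues. Lemmas \ref{lemlower} and \ref{lemupper} give
\[
P_{h,i}(\gamma)=0\qquad\text{and}\qquad\gamma=p^{d(h)}\prod_{j=1}^h\alpha_j(\chi')^{\varepsilon_j}
\]
for some signs $\varepsilon_j$.

The pair $(\chi',\rho')$ is a quotient of $\HH_i(b')$. Proposition \ref{propFS} for $b'$ shows that $\phi(\rho')$ has Frobenius eigenvalues $1$ and $\alpha_j(\chi')^{\pm1}$. The same proposition for $b$ then shows that, up to inversion, the $\alpha_j(\chi')$ are $h$ of the $g$ Satake parameters of $\chi$. Consequently $\chi(T)=0$ for the element
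\[
T=\prod_{\substack{B\subset\{1,\dotsc,g\}\\ \#B=h}}\ \prod_{\varepsilon\in\{\pm1\}^B}P_{h,i}\Bigl(p^{d(h)}\prod_{j\in B}\alpha_j^{\varepsilon_j}\Bigr)\in\Hk,
\]
which does not depend on $(\chi,\rho)$.

On the other hand, the assumption $i<d(h)-E_h$ gives
\[
\Bigl|p^{d(h)}\prod_{j\in B}\alpha_j(\varphi)^{\varepsilon_j}\Bigr|\leq p^{d(h)+E_h}<p^{2d(h)-i}
\]
for all $B$ and $\varepsilon$. By Lemma \ref{lemlower} none of these numbers is a root of $P_{h,i}$, so $\varphi(T)\neq0$. Now apply Lemma \ref{lemsupp} to the zero locus of $T$.
\end{proof}

\begin{remark}\label{remtemp}
Let $b$ be supersingular, and let $\varphi$ be of Saito--Kurokawa type. Then $d-E_g=2s$. So at $\varphi$ the homology of $\M_{\red}$ is concentrated in the top degree.

By \cite{Vie}, Theorem 2, the top homology is compactly induced from the stabilizer $K_J\subset J$ of one irreducible component. This stabilizer is a parahoric subgroup \cite{HZZ}. The irreducible quotients of the top homology therefore lie in the unramified principal series of $J$. Let $m=\lfloor g/2\rfloor$, and let $D$ be the quaternion division algebra over $\Q_p$. A minimal Levi subgroup of $J$ is $(D^{\times})^m\times\Q_p^{\times}$ for even $g$, and $(D^{\times})^m\times D^{\times}$ for odd $g$. Parameters are compatible with parabolic induction (\cite{FS}, Corollary IX.7.3). So the Satake parameters that occur are $u_jp^{1/2},u_jp^{-1/2}$ for $1\leq j\leq m$, together with $p$ if $g$ is odd. For the unitary principal series we have $|u_j|=1$, which gives (\ref{eqSK}).
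\end{remark}

For the global argument we need a version of Theorem \ref{thmloc} with torsion coefficients. Let $r_b$ be the dimension of a central leaf with Newton polygon $b$. It is the value of the sum of the positive roots on the Newton cocharacter. In the case of Theorem \ref{thmloc}(2) we have
\begin{equation}\label{eqrb}
r_b=g+(g-1)+\dotsb+(h+1)=d-d(h).
\end{equation}
Put $E(b)=E_h$ in this case, and $E(b)=-\infty$ in the case of Theorem \ref{thmloc}(1).

\begin{corollary}\label{cortors}
There are a finite extension of $\Q_{\ell}$ with ring of integers $O$ and an element $T_0\in\Hk_O$ with $\varphi(T_0)\neq0$ such that
\[
T_0\cdot H^n_c(M_b,O/\ell^t)=0
\]
for all $b$, all $t\geq1$ and all $n>d+r_b+E(b)$.
\end{corollary}
\begin{proof}
By (\ref{eqrb}), the condition on $n$ is the condition of Theorem \ref{thmloc} on $i=2d-n$. Only finitely many pairs $(b,n)$ give nonzero groups. So a single $T\in\Hk$ with $\varphi(T)\neq0$ kills all the $\HH_{2d-n}(b)$ in question. After scaling, $T$ lies in $\Hk_O$ for some $O$.

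Then $T$ maps $H^n_c(M_b,O)$ to its torsion submodule. As $H^n_c(M_b,O)$ is finitely generated over $O[J_b]$, it is killed by $\ell^aT$ for large $a$. Finally, $H^n_c(M_b,O/\ell^t)$ is an extension of a submodule of $H^{n+1}_c(M_b,O)$ by a quotient of $H^n_c(M_b,O)$. We may take $T_0=(\ell^aT)^2$.
\end{proof}

\section{Restriction to the supersingular locus}\label{seclef}

Let $\Y$ be the analytification of the Siegel modular variety of level $N$ over $C$. Let $\Y^{\sss}\subset\Y$ be the open tube of $S$. It is stable under Hecke correspondences.

Let $\Lambda=O/\ell^t$. Let $L$ be a local system of free $\Lambda$-modules that comes from a representation of the Galois group of a covering of level $N\ell^a$. There are canonical isomorphisms
\begin{equation}\label{eqcomp}
H^i(X,L)\cong H^i(\Y,L),\qquad H^i(S,L)\cong H^i(\Y^{\sss},L),
\end{equation}
and they are compatible with restriction. The first one also holds with compact supports. It follows from the existence of good toroidal compactifications, see \cite{FC} and \cite{LS}. The second one is again \cite{Ber}, Section 3.

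We use the following form of Mantovan's formula \cite{Man}, due to Hamann and Lee.

\begin{proposition}[\cite{HL}, Theorem 1.17 and Section 3]\label{propMan}
The complex $R\Gamma_c(\Y,\Lambda)$ has a finite $\Hk_O$-equivariant filtration, with one graded piece for each symmetric Newton polygon $b$ of height $2g$. Its first step is $R\Gamma_c(\Y^{\sss},\Lambda)$ and belongs to the supersingular polygon. The graded piece for $b$ is
\begin{equation}\label{eqgr}
I_b\otimes^{L}_{C_c^{\infty}(J_b,\Lambda)}R\Gamma_c(M_b,\Lambda)[2r_b].
\end{equation}
Here $I_b$ is a complex of smooth representations of $J_b$ with cohomology in degrees at most $r_b$, and $\Hk_O$ acts through the second factor.
\end{proposition}

In \cite{HL} the coefficients are $\overline{\FF}_{\ell}$. We recall the construction, which is the same for $\Lambda$. Compare also \cite{DHKZ}, Sections 5.3 and 5.4.

The filtration comes from excision for the Newton stratification of the flag variety, applied to $R\pi_{\mathrm{HT}!}\Lambda$, where $\pi_{\mathrm{HT}}$ is the Hodge--Tate period map. The open stratum corresponds to $\Y^{\sss}$. The stratum of $b$ is the quotient of the Rapoport--Zink space of infinite level by an extension of $J_b$ by a unipotent group of dimension $r_b$. The product formula for the fibres of $\pi_{\mathrm{HT}}$, which is a statement about spaces, shows that $R\pi_{\mathrm{HT}!}\Lambda$ on this stratum comes from the classifying stack of that extension. The projection formula then gives (\ref{eqgr}), and the unipotent group accounts for the shift. Up to a character of $J_b$, one has $I_b=R\Gamma(\mathrm{Ig}^{b,*},j_!\Lambda)$. Here $j$ is the inclusion of the Igusa variety into its partial minimal compactification $\mathrm{Ig}^{b,*}$. The latter is affine of dimension $r_b$, so the bound on the degrees is Artin's vanishing theorem.

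\subsection{Proof of Theorem \ref{thmlef}}
Let $O$ and $T_0$ be as in Corollary \ref{cortors}. After enlarging $O$, we may assume that $V$ comes from an $O$-lattice stable under $G(\Z_{\ell})$. Let $V_O$ be the corresponding sheaf, and put $V_t=V_O/\ell^t$. In this proof, a \emph{fixed} power of $T_0$ is one whose exponent does not depend on $t$ or $N$. We prove (2) first.

Truncate $R\Gamma_c(M_b,\Lambda)$ in degrees at most $d+r_b+E(b)$. The derived tensor product is right exact. So the truncation contributes to (\ref{eqgr}) only in degrees at most
\[
r_b+\bigl(d+r_b+E(b)\bigr)-2r_b=d+E(b).
\]
There are at most $2d+1$ remaining cohomology groups of $R\Gamma_c(M_b,\Lambda)$, and each is killed by $T_0$. Hence $T_0^{2d+1}$ kills the cohomology of (\ref{eqgr}) in all degrees $n>d+E(b)$.

If $b$ is not supersingular, then $E(b)\leq E_{g-1}$. Let $\mathcal{B}=\Y\setminus\Y^{\sss}$. By Proposition \ref{propMan}, a fixed power of $T_0$ kills
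\begin{equation}\label{eqB}
H^n_c(\mathcal{B},\Lambda)\qquad\text{for }n>d+E_{g-1}.
\end{equation}

Next we introduce coefficients. Choose a covering $\mathcal{B}'\to\mathcal{B}$ of level $N\ell^a$, with Galois group $\Delta$, on which $V_t^{\vee}$ is constant. Let $U$ be its fibre. The projection formula gives
\[
R\Gamma_c(\mathcal{B},V_t^{\vee})\cong R\Gamma_c(\mathcal{B}',\Lambda)\otimes^L_{\Lambda[\Delta]}U.
\]
This is compatible with the Hecke operators at $p$, since they commute with $\Delta$. So $H^n_c(\mathcal{B},V_t^{\vee})$ is filtered by subquotients of the groups
\[
\mathrm{Tor}^{\Lambda[\Delta]}_{n'-n}\bigl(H^{n'}_c(\mathcal{B}',\Lambda),U\bigr),\qquad n\leq n'\leq 2d.
\]
We apply (\ref{eqB}) at level $N\ell^a$. It follows that a fixed power $T$ of $T_0$ kills $H^n_c(\mathcal{B},V_t^{\vee})$ for all $t$ and all $n>d+E_{g-1}$. By excision,
\begin{equation}\label{eqimage}
T\cdot H^n_c(\Y,V_t^{\vee})\subset\mathrm{im}\bigl(H^n_c(\Y^{\sss},V_t^{\vee})\to H^n_c(\Y,V_t^{\vee})\bigr).
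\end{equation}

Now let $i<d-E_{g-1}$ and $n=2d-i$. Let $x\in H^i(X,V_t)$ restrict to zero on $S$. By (\ref{eqcomp}) it restricts to zero on $\Y^{\sss}$. Under the Poincar\'e pairing it is therefore orthogonal to the right hand side of (\ref{eqimage}). For every $y\in H^n_c(\Y,V_t^{\vee})$ we get
\[
\langle Tx,y\rangle=\langle x,Ty\rangle=0.
\]
The pairing is perfect, so $Tx=0$. As $T$ does not depend on $t$, it kills the kernel of $H^i(X,V_O)\to H^i(S,V_O)$. Tensoring with $\Ql$ proves (2).

For (1), we use that $E(b)\leq E_g$ for every $b$, including the supersingular one. The same argument with $\Y$ in place of $\mathcal{B}$ shows that a fixed power of $T_0$ kills $H^n_c(\Y,V_t^{\vee})$ for $n>d+E_g$. By duality it kills $H^i(X,V)$ for $i<d-E_g$. Since $T_0$ is invertible on $H^i(X,V)_{\varphi}$, this space is zero.\qed

\section{Cycle classes}\label{seccyc}

As $S$ is projective and of pure dimension $s$, we have
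\[
H^{2s}(S,V^{\vee})=\bigoplus_Z H^{2s}_c(Z^{\circ},V^{\vee}).
\]
By Poincar\'e duality on the $Z^{\circ}$ and on $X$, the map $\cl$ is the transpose of the restriction map
\begin{equation}\label{eqres}
H^{2s}(X,V^{\vee})(s)\longrightarrow H^{2s}(S,V^{\vee})(s).
\end{equation}

\begin{proposition}\label{propcyc}
Suppose that each exponent of $\varphi$ is at most the corresponding entry on the right hand side of (\ref{eqSK}). Then $H^n_c(X,V)_{\varphi}=0$ for $n>2c$, and $H^{2c}_c(X,V)(c)_{\varphi}$ lies in the image of $\cl$.
\end{proposition}
\begin{proof}
We have $e_1+e_2\leq\frac32$, so $\varphi$ is short. The entries in (\ref{eqSK}) add up to $\delta$, and the last one is $\frac12$. Hence $E_g\leq\delta$ and $E_{g-1}\leq\delta-\frac12$. The first assertion is now dual to Theorem \ref{thmlef}(1).

Moreover $2s=d-\delta<d-E_{g-1}$. By Theorem \ref{thmlef}(2), the kernel of (\ref{eqres}) is killed by some $T$ with $\varphi(T)\neq0$. As $T$ is self-adjoint, $T\cdot H^{2c}_c(X,V)(c)$ is orthogonal to this kernel. So it lies in the image of $\cl$. Finally, $T$ is invertible on $H^{2c}_c(X,V)(c)_{\varphi}$.
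\end{proof}

\subsection{Proof of Theorem \ref{thmSK}}
This is the case of equality in Proposition \ref{propcyc}.\qed

\subsection{Two consequences}
Let $E$ be as in Section \ref{secfrob}. Let $I$ be the group over $\Q$ of self-quasi-isogenies of $E_k^g$ that respect the product polarization up to a scalar. It is a definite quaternionic unitary similitude group, with $I(\Q_p)=J$ and $I(\A_f^p)\cong G(\A_f^p)$. Let $K^p\subset G(\A_f^p)$ be the principal congruence subgroup of level $N$. The uniformization theorem states that
\[
S\cong I(\Q)\backslash\bigl(\M_{\red}\times G(\A_f^p)/K^p\bigr).
\]
The pullback of $V$ to each copy of $\M_{\red}$ is constant. The stabilizer in $I(\Q)$ of an irreducible component of the product is finite, and hence trivial as $N\geq3$. So each $Z^{\circ}$ is isomorphic to an open subset of an irreducible component $\widetilde Z$ of $\M_{\red}$, and $V$ is constant on it.

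By \cite{Vie}, Theorem 2, the set of irreducible components of $\M_{\red}$ is $J/K_J$. Let $V_0$ be the representation of $G$ defining $V$. Then $H^{2s}(S,V)(s)$ is identified with the space of algebraic modular forms
\[
\mathcal{A}(V)=\{f:I(\Q)\backslash I(\A_f)/K_J\to V_0\mid f(xu)=u_{\ell}^{-1}f(x)\text{ for all }u\in K^p\}.
\]
This identification and the restriction to $S$ commute with the Hecke operators away from $p$. Theorem \ref{thmlef}(2) thus gives the following.

\begin{corollary}\label{corJL}
If $\varphi$ is of Saito--Kurokawa type, integration over the irreducible components of $S$ defines an injection
\[
H^{2s}(X,V)(s)_{\varphi}\hookrightarrow\mathcal{A}(V)
\]
that is equivariant for the Hecke operators away from $p$.\qed
\end{corollary}

For example, suppose that a cycle of codimension $s$ on $X$ has intersection number zero with every component of $S$. Then the $\varphi$-component of its cohomology class vanishes.

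Let now $f:A^r\to X$ be the $r$th fibre power of the universal abelian scheme. The eigenspaces of multiplication by $\ell$ on $A^r$ give a decomposition
\[
H^n_c(A^r,\Ql)=\bigoplus_w H^{n-w}_c(X,R^wf_*\Ql).
\]

\begin{corollary}\label{corKS}
Let $\varphi$ be of Saito--Kurokawa type, and let $w$ be even. Every element of
\[
H^{2c}_c(X,R^wf_*\Ql)(c+\tfrac w2)_{\varphi}\subset H^{2c+w}_c(A^r,\Ql)(c+\tfrac w2)
\]
is a linear combination of classes of complete subvarieties of $A^r$.
\end{corollary}
\begin{proof}
By Theorem \ref{thmSK} it suffices to consider $\cl(v)$ for a section $v$ of $R^wf_*\Ql(\frac w2)$ over some $Z^{\circ}$. Over $\widetilde Z$, a multiple of the universal quasi-isogeny is an isogeny from the constant abelian scheme $E^{gr}\times\widetilde Z$ to the pullback of $A^r$. This gives a proper map $\theta:E^{gr}\times\widetilde Z\to A^r$.

Pushforward along the isogeny identifies $v$ with a class $v'\in H^w(E_k^{gr},\Ql)(\frac w2)$. As $\theta$ commutes with multiplication by $\ell$, the map $\theta_*$ respects the decomposition above, and $\cl(v)=\theta_*(v'\times[\widetilde Z])$. Since $E$ is supersingular, $H^2(E_k^{gr},\Ql)(1)$ is spanned by divisor classes, and these generate the even cohomology. So $v'$ is algebraic.
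\end{proof}

\section{Interior cohomology}\label{secint}

We use the following two results.

Let $\Pi$ be a discrete automorphic representation of $Sp_{2g}$ over $\Q$. By \cite{Art}, Theorem 1.5.2, it has a parameter $\boxplus_j\tau_j[n_j]$. Here $\tau_j$ is a self-dual cuspidal representation of $GL_{m_j}$, and $\sum_j m_jn_j=2g+1$. In the standard representation of $SO_{2g+1}$, the infinitesimal character of $\Pi_{\infty}$ consists of the numbers
\[
x+\tfrac{n_j-1}{2},\ x+\tfrac{n_j-3}{2},\ \dotsc,\ x-\tfrac{n_j-1}{2},
\]
where $j$ varies and $x$ runs through the infinitesimal character of $\tau_{j,\infty}$. If $\Pi_p$ is unramified, then so are the $\tau_{j,p}$ (\cite{Tai}, Lemma 4.1.1). The Satake parameter of $\Pi_p$ then consists of the numbers
\[
yp^{(n_j-1)/2},\ yp^{(n_j-3)/2},\ \dotsc,\ yp^{-(n_j-1)/2},
\]
where $y$ runs through the Satake parameter of $\tau_{j,p}$.

Secondly, let $\tau$ be a self-dual cuspidal representation of a general linear group over $\Q$ that is regular algebraic up to a twist. Then its unramified components are tempered (\cite{Clo}, \cite{Car}).

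\subsection{Proof of Theorem \ref{thmint}}
Let $\varphi$ occur in $H^n_!(X,V)$. Each connected component of the complex Siegel modular variety is a congruence quotient for $Sp_{2g}$ and is preserved by $\Hk$. Interior cohomology classes are represented by square-integrable harmonic forms. So $\varphi$ is the character of $\Pi_p$ for a discrete automorphic representation $\Pi$ of $Sp_{2g}$, unramified at $p$, with infinitesimal character
\[
\Xi=\{0\}\cup\{\pm(\xi_j+g+1-j)\mid 1\leq j\leq g\}.
\]
These are $2g+1$ distinct integers. Hence each $\tau_j$ is regular algebraic up to a twist, and $\tau_{j,p}$ is tempered.

As no three of the $\xi_j$ are equal, $\Xi$ contains no three consecutive positive integers. If $g$ is even, then $\xi_g>0$, so $1\notin\Xi$. If $g$ is odd, then $\xi_{g-1}>0$, so $\Xi$ does not contain both $1$ and $2$. Thus the only possible run of more than two consecutive integers in $\Xi$ is $\{-1,0,1\}$, and it can occur only for odd $g$. It follows that all $n_j$ are at most $2$, except that for odd $g$ there may be one index with $(m_j,n_j)=(1,3)$.

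Therefore all exponents of $\varphi$ lie in $\{0,\frac12\}$, except that $e_1$ may equal $1$ if $g$ is odd. So Proposition \ref{propcyc} applies to every $\varphi$ that occurs in the interior cohomology. As $H^n_c(X,V)_{\varphi}$ surjects onto $H^n_!(X,V)_{\varphi}$, both assertions follow.\qed

\begin{remark}\label{remexist}
We indicate how known results produce classes of Saito--Kurokawa type in every genus. This is not used above. Let $m=\lfloor g/2\rfloor$ and $a_1\geq\dotsb\geq a_m\geq0$. Let $V$ have highest weight $(a_1,a_1,\dotsc,a_m,a_m)$, followed by $0$ if $g$ is odd. The constant sheaf is included.

Choose two primes $q,q'$ different from $p$. For $1\leq j\leq m$ choose a newform $\tau_j$ of weight $2(a_j+g+2-2j)$, trivial character and level prime to $p$. Do this in such a way that at $q$, and also at $q'$, the $\tau_j$ are supercuspidal and pairwise non-isomorphic. Consider the parameter
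\[
\tau_1[2]\boxplus\dotsb\boxplus\tau_m[2]\boxplus\mathbf{1}[2g+1-4m].
\]
Its character $\varphi$ at $p$ is of Saito--Kurokawa type. Its real packet is an Adams--Johnson packet \cite{AMR}. The packet has a member attached to the Levi subgroup $U(1,1)^m\times Sp_{2g-4m}(\mathbb{R})$, whose cohomology begins in degree $d-\delta=2s$. The packet at $q$ is Aubert dual to a discrete $L$-packet, and it realizes every character of the global component group \cite{AGIKMS}.

Arthur's multiplicity formula therefore gives a discrete representation $\Pi$ that has this real component and is unramified at $p$. It contributes to $H^{2s}(X,V)_{\varphi}$ for suitable $N$; if $\Pi$ is residual, this follows from \cite{RS}. As $V$ is self-dual up to a twist, $H^{2c}_c(X,V)_{\varphi}\neq0$. For even $g$, the packet at $q'$ contains a supercuspidal representation \cite{Moe}. So $\Pi$ can be taken to be cuspidal, and then $H^{2c}_!(X,V)\neq0$ as well. If $a_1>\dotsb>a_m>0$, this local system satisfies the hypothesis of Theorem \ref{thmint}.
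\end{remark}

\end{document}
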